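\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}[section]

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\re}{\mathrm{Re}\,}

\begin{document}

\title{SIMILARITY AND DILATION PROBLEMS FOR NEST ALGEBRAS AND LOGMODULAR ALGEBRAS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Morita theory of a dual operator algebra is built on its completely
contractive normal representations. We study when complete contractivity is
automatic. We solve the similarity problem for separably acting nest algebras:
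every bounded normal representation is similar to a completely contractive one
if and only if the number of atoms in a finite rank interval of the nest is
bounded. In particular the upper triangular operators on $\ell^2$ have normal
representations, of norm arbitrarily close to one, which are not completely
bounded. We also prove that every contractive representation of a logmodular
algebra extends to a positive map on the ambient $C^*$-algebra. Hence all
contractive representations of $H^\infty$, and of every logmodular uniform
algebra, are completely contractive.
\end{abstract}

\section{Introduction.}

In \cite{ele} Eleftherakis studies a unital dual operator algebra $\cl A$ through
the category $_{\cl A}\mathfrak M$ of its completely contractive normal
representations. He classifies CSL algebras up to $\Delta$-equivalence and shows
that similar nest algebras have equivalent categories. Isomorphism in
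$_{\cl A}\mathfrak M$ is similarity, so two classical questions decide how much
of the representation theory this category contains. The \emph{similarity
problem} asks whether every bounded representation is similar to a completely
contractive one. The \emph{dilation problem} asks whether every contractive
representation is completely contractive.

For $C^*$-algebras the similarity problem is Kadison's. After the partial
solutions in \cite{bunce}, \cite{chr}, \cite{haa}, an affirmative answer was given
in the recent preprint \cite{oai}. For the disc algebra it is Halmos's problem,
which Pisier answered negatively \cite{pis1}. Pisier \cite{pis2} and, for normal
representations, Le Merdy \cite{lm} related the problem to factorizations of
bounded length; see the survey \cite{pis3}. For nest algebras, Paulsen, Power and
Ward proved that contractive normal representations are completely contractive
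\cite{ppw}, a fact used to construct the functor of \cite[Proposition 3.6]{ele}.
To our knowledge the similarity problem for nest algebras has remained open, even
for the upper triangular operators on $\ell^2$. The dilation problem for
logmodular algebras goes back to Foia\c{s} and Suciu \cite{fs}. Paulsen and
Raghupathi \cite{pr} extended every $2$-contractive representation of such an
algebra to a positive map, and left the contractive case open even for $H^\infty$.

In sections 2 and 3 we solve the similarity problem for separably acting nest
algebras (Theorem \ref{main}). The answer is affirmative exactly when the finite
rank intervals of the nest contain boundedly many atoms. Otherwise it fails
already for normal representations of norm at most $1+\epsilon$. The
counterexamples exist for many CSL algebras as well. In section 4 we show that
every contractive representation of a logmodular algebra has a positive extension
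(Theorem \ref{logmod}). This solves the dilation problem for logmodular uniform
algebras. In section 5 we determine the $\Delta$-equivalence classes of nest
algebras on which the similarity problem has an affirmative answer throughout,
and we give examples.

The representations of section 2 are of the Foguel--Hankel type used in
\cite{pis1} and \cite{dp}. Those papers have anticommuting coefficients. We use
instead unitary matrices which behave like free generators up to a prescribed
matrix size, so the bound does not depend on the ranks of the atoms. Separating
bounded from completely bounded norms by such matrices is an idea from the theory
of exact operator spaces \cite{jp}. Lemma \ref{corner} is the familiar argument
for properly infinite algebras, cf.\ \cite{haa}. Section 4 starts from the map
$g^*g\mapsto\pi(g)^*\pi(g)$, as in \cite{fs}, \cite{pr}, and linearizes it by an
invariant mean, a method going back to Lindenstrauss \cite{lin}.

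We now fix the terminology. A \textbf{representation} of a unital operator algebra
is a bounded unital homomorphism into some $B(K)$. It is \textbf{normal} if it is
$w^*$-continuous. Unlike \cite{ele}, we do not include complete contractivity in
these definitions. Linear maps and multiplication by operators act on matrices
entrywise. By Paulsen's theorem \cite[Theorem 9.1]{paul}, a representation is
similar to a completely contractive one if and only if it is completely bounded.
An algebra has the \textbf{(normal) similarity property} if all its (normal)
representations are completely bounded.

A \textbf{CSL} is a complete lattice $\cl L$ of commuting projections on a Hilbert
space $H$ containing $0$ and $I$, and a \textbf{nest} is a totally ordered CSL. We
write $\Alg(\cl L)=\{x\in B(H):P^\bot xP=0\text{ for all }P\in\cl L\}$. An
\textbf{interval} is a projection $P-Q$ with $Q<P$ in $\cl L$. Compression to an
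interval is a completely contractive normal representation of $\Alg(\cl L)$. An
\textbf{atom} is an interval $F$ with $FP\in\{0,F\}$ for all $P\in\cl L$. Every
finite rank interval is a finite sum of atoms. For atoms $F,F'$ we write
$F\preceq F'$ if every $P\in\cl L$ which dominates $F'$ dominates $F$. This is a
partial order. If $F\preceq F'$ then $FB(H)F'\subset\Alg(\cl L)$, and otherwise
$F\Alg(\cl L)F'=0$.

\begin{definition}
The \textbf{depth} $d(\cl L)$ is the supremum of the cardinalities of the chains
of atoms which lie under a single finite rank interval. It is $0$ if there is no
such interval.
\end{definition}

Thus the depth of a nest is the supremum of the numbers of atoms in its finite
rank intervals. For matrices $a_0,\dots,a_{K-1}$ of the same size we put
$$\|(a_k)\|_{rc}=\max\Big\{\Big\|\sum_ka_k^*a_k\Big\|^{1/2},\
\Big\|\sum_ka_ka_k^*\Big\|^{1/2}\Big\}.$$
We shall use three known results.

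\begin{theorem}\label{free} \cite{hp}, \cite{ht}
Let $g_0,\dots,g_{K-1}$ be the generators of a free group and $\lambda$ its left
regular representation. There are unitary matrices
$U^{(D)}_0,\dots,U^{(D)}_{K-1}\in M_D$, $D\in\bb N$, such that for every $m$ and
all $a_0,\dots,a_{K-1}\in M_m$,
$$\limsup_{D\to\infty}\Big\|\sum_ka_k\otimes U_k^{(D)}\Big\|
=\Big\|\sum_ka_k\otimes\lambda(g_k)\Big\|\le2\|(a_k)\|_{rc}.$$
\end{theorem}

The inequality is from \cite{hp}. The equality holds because \cite{ht} embeds the
reduced $C^*$-algebra of the free group in $\prod M_D/\bigoplus M_D$. By \cite{cm},
independent Haar unitaries have this property almost surely.

\begin{theorem}\label{sim} \cite[Theorem 13.20]{dav}
Suppose that two nests $\cl N,\cl M$ on separable Hilbert spaces admit an order
isomorphism which preserves the ranks of intervals. Then for every $\epsilon>0$
there is an invertible $T$ with $\|T\|,\|T^{-1}\|<1+\epsilon$ and
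$T\Alg(\cl N)T^{-1}=\Alg(\cl M)$.
\end{theorem}

\begin{theorem}\label{delta} \cite[Theorems 1.2 and 3.2]{ele}
The algebras of two CSLs $\cl L_1,\cl L_2$ are $\Delta$-equivalent if and only if
some $*$-isomorphism $\cl L_1''\to\cl L_2''$ maps $\cl L_1$ onto $\cl L_2$.
\end{theorem}

\section{Representations which are not completely bounded.}

\begin{lemma}\label{unitaries}
For all $K,m\in\bb N$ there are $D\in\bb N$ and unitaries
$U_0,\dots,U_{K-1}\in M_D$ such that
$$\Big\|\sum_ka_k\otimes U_k\Big\|\le3\|(a_k)\|_{rc}\qquad
\text{for all }a_0,\dots,a_{K-1}\in M_m.$$
\end{lemma}
\textbf{Proof} The functions $(a_k)\mapsto\|\sum_ka_k\otimes U_k^{(D)}\|$ are
$K$-Lipschitz for the norm $\|\cdot\|_{rc}$. Choose a finite $\frac1{2K}$-net in
the unit sphere of this norm. By Theorem \ref{free}, for large $D$ the function is
at most $5/2$ on the net. It is then at most $3$ on the sphere. $\qquad\Box$

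\begin{definition}
An \textbf{$n$-chain} for a unital operator algebra $\cl A$ consists of
\begin{enumerate}
\item[(i)] a completely contractive representation $\theta$ of $\cl A$ by block
upper triangular operators on a finite dimensional space
$G=G_0\oplus\dots\oplus G_n$;
\item[(ii)] a contraction $a\in\cl A$ and unit vectors $\xi_j\in G_j$ with
$\theta(a)\xi_0=0$ and $\theta(a)\xi_j=\xi_{j-1}$ for $1\le j\le n$.
\end{enumerate}
\end{definition}

The constants in the next theorem do not depend on the dimensions of the spaces
$G_j$.

\begin{theorem}\label{chain}
Suppose that $\cl A$ has an $n$-chain, $n\ge2$, and let $K=\lfloor\log_2n\rfloor$.
For every $t>0$ there is a finite dimensional representation $\pi$ of $\cl A$,
which factors through $\theta$, such that
$$\|\pi\|\le1+7t,\qquad\|\pi\|_{cb}\ge\frac{t\sqrt K}{6}.$$
\end{theorem}
\textbf{Proof} Let $E_j$ be the projection onto $G_j$ and $\cl T$ the algebra of
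block upper triangular operators on $G$. For $x\in\cl T$ and $0\le r\le n$ put
$x_r=\sum_iE_ixE_{i+r}$. Let $f_0,\dots,f_n$ be the standard basis of
$\bb C^{n+1}$, with matrix units $f_{ij}$. Let $s$ be the truncated shift,
$sf_j=f_{j+1}$ for $j<n$ and $sf_n=0$. Define
$$\sigma(x)=\sum_{r=0}^nx_r\otimes s^r,\qquad
\tau(x)=\sum_{r=0}^nx_r\otimes s^{*r}.$$
These maps are unital homomorphisms because $(xy)_r=\sum_{p+q=r}x_py_q$. They are
contractive. Indeed, let $v$ be the bilateral shift on
$\ell^2(\bb Z)\supset\bb C^{n+1}$ and $w$ the unitary $\sum_iE_i\otimes v^i$. Then
$\sigma(x)$ is a compression of $w^*(x\otimes I)w$ and $\tau(x)$ is a compression
of $w(x\otimes I)w^*$.

For $0\le k<K$, so that $2^k\le n/2$, put
$$Y_k=2^{-k}\sum_{i+j=2^k}j\,f_{ij},\qquad
Z_k=-2^{-k}\sum_{i+j=2^k}i\,f_{ij}.$$
Comparing matrix entries we find, for $0\le r\le n$,
\begin{equation}\label{comm}
Y_ks^r-s^{*r}Y_k=Z_ks^r-s^{*r}Z_k=r\,2^{-k}\sum_{i+j+r=2^k}f_{ij}.
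\end{equation}
We may therefore define $\delta_k$ on $\cl T$ by either of the formulas
\begin{equation}\label{two}
\delta_k(x)=(I\otimes Y_k)\sigma(x)-\tau(x)(I\otimes Y_k)
=(I\otimes Z_k)\sigma(x)-\tau(x)(I\otimes Z_k).
\end{equation}
It satisfies $\delta_k(I)=0$ and
$\delta_k(xy)=\delta_k(x)\sigma(y)+\tau(x)\delta_k(y)$.

The matrices $\sum_kY_k^*Y_k$ and $\sum_kZ_kZ_k^*$ are diagonal, and the $j$-th
entry of each is $\sum_{k:\,2^k\ge j}j^24^{-k}\le4/3$. So the column $(Y_k)$ and
the row $(Z_k)$ have norm at most $2/\sqrt3$. We estimate the column
$(\delta_k(x))$ by the first formula in (\ref{two}) and the row $(\delta_k(x))$ by
the second. This gives
$$\|(\delta_k(x))\|_{rc}\le\frac4{\sqrt3}\|x\|.$$
Take the unitaries $U_k\in M_D$ of Lemma \ref{unitaries} for $m=(n+1)\dim G$, and
let $\delta(x)=\sum_k\delta_k(x)\otimes U_k$. Then
$\|\delta(x)\|\le4\sqrt3\|x\|\le7\|x\|$. It follows that
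$$\pi(b)=\left(\begin{array}{cc}\tau(\theta(b))\otimes I&t\,\delta(\theta(b))\\
0&\sigma(\theta(b))\otimes I\end{array}\right),\qquad b\in\cl A,$$
is a representation with $\|\pi\|\le1+7t$.

For the lower bound let $\overline U_l$ be the entrywise conjugate of $U_l$ and
$$X=\sum_{l=0}^{K-1}a^{2^l}\otimes\overline U_l\in M_D(\cl A).$$
The Sz.-Nagy dilation theorem and Lemma \ref{unitaries}, applied to scalar
coefficients, give
$$\|X\|\le\sup_{|z|=1}\Big\|\sum_lz^{2^l}\overline U_l\Big\|\le3\sqrt K.$$
The upper right corner of $\pi(X)$ is $tC$, where
$$C=\sum_{k,l}\delta_k\big(\theta(a)^{2^l}\big)\otimes U_k\otimes\overline U_l.$$
Let $\xi=(n+1)^{-1/2}\sum_j\xi_j$. By (\ref{comm}), every $y\in\cl T$ satisfies
$$\langle\delta_k(y)(\xi\otimes f_0),\xi\otimes f_0\rangle
=\langle y_{2^k}\xi,\xi\rangle .$$
The operator $y=\theta(a)^{2^l}$ maps $\xi_j$ to $\xi_{j-2^l}$ when $j\ge2^l$ and
to $0$ otherwise. For this $y$ the above number is $0$ if $k\ne l$ and is
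$1-2^k/(n+1)\ge1/2$ if $k=l$. Let $(h_p)$ be the standard basis of $\bb C^D$. The
unit vector $\omega=D^{-1/2}\sum_ph_p\otimes h_p$ is fixed by each
$U_k\otimes\overline U_k$. Therefore
$$\|C\|\ge\langle C(\xi\otimes f_0\otimes\omega),\xi\otimes f_0\otimes\omega\rangle
\ge K/2,$$
and $\|\pi\|_{cb}\ge t\|C\|/\|X\|\ge t\sqrt K/6$. $\qquad\Box$

\begin{corollary}\label{csl}
Let $\cl L$ be a CSL of infinite depth and $\epsilon>0$. Then $\Alg(\cl L)$ has a
normal representation of norm at most $1+\epsilon$, on a separable Hilbert space,
which is not completely bounded.
\end{corollary}
\textbf{Proof} Let $E$ be a finite rank interval and $F_0\prec\dots\prec F_n$ a
longest chain of atoms under $E$. Give an atom $F\le E$ height $i$ if the longest
chain under $E$ with top element $F$ has $i+1$ members. Let $G_i$ be the span of
the atoms of height $i$. Height is strictly increasing for $\prec$, so the
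compression $\theta$ of $\Alg(\cl L)$ to $EH=\bigoplus_iG_i$ is block upper
triangular. Also $F_i$ has height $i$. Choose unit vectors $\xi_i\in F_iH$. The
partial isometry $a=\sum_{i=1}^n\langle\,\cdot\,,\xi_i\rangle\xi_{i-1}$ belongs to
$\Alg(\cl L)$, and we obtain an $n$-chain with $\theta$ normal.

By hypothesis this can be done for arbitrarily large $n$. Apply Theorem
\ref{chain} with $t=\epsilon/7$ along a sequence $n\to\infty$, and take the direct
sum of the resulting normal representations. $\qquad\Box$

\section{The similarity problem for nest algebras.}

In the lemmas of this section $\cl N$ is a nest of finite depth $d$ on a separable
Hilbert space $H$, and $\cl A=\Alg(\cl N)$. We denote by $f$ the sum of the finite
rank atoms and put $e=I-f$. We first change the nest by a similarity so that there
is enough room under $e$.

\begin{definition}
The nest $\cl N$ is \textbf{ample} if
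\begin{enumerate}
\item[(a)] for every $n$ there are $s_1,\dots,s_n\in\cl N'$ with $s_i=es_ie$,
$s_i^*s_i=e$ and $s_i^*s_j=0$ for $i\ne j$;
\item[(b)] $eF$ has infinite rank for every interval $F$ of infinite rank.
\end{enumerate}
\end{definition}

\begin{lemma}\label{ample}
There is an order isomorphism from $\cl N$ onto an ample, separably acting nest
which preserves the ranks of intervals.
\end{lemma}
\textbf{Proof} Fix an injective positive operator $h$ of trace one. The map
$N\mapsto\mathrm{tr}(hN)$ is an order isomorphism of $\cl N$ onto a compact set
$\Omega\subset[0,1]$. Write $N_t$ for the projection corresponding to
$t\in\Omega$. Let $\mu$ be a finite nonatomic measure whose support is the perfect
kernel of $\Omega$, with $\mu=0$ if $\Omega$ is countable. Let $H_c$ be the
orthogonal complement of all the atoms. On
$H\oplus(H_c\otimes\ell^2)\oplus(L^2(\mu)\otimes\ell^2)$ define
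$$M_t=N_t\oplus(N_t|_{H_c}\otimes I)\oplus(\chi_{[0,t]}\otimes I),\qquad
t\in\Omega.$$
Each summand preserves suprema and infima, so these projections form a nest order
isomorphic to $\cl N$. The two new summands vanish on atoms. Hence the atoms, and
the ranks of all intervals, are unchanged.

For the new nest, $e$ is the sum of the infinite rank atoms and of a part on which
the nest has infinite multiplicity. This gives (a).

For (b) let $F=M_t-M_s$ have infinite rank and put $\Omega_0=\Omega\cap[s,t]$. If
$\Omega_0$ is uncountable then $\mu((s,t])>0$, and $eF$ has infinite rank. If
$\Omega_0$ is countable we claim that $F$ dominates an atom of infinite rank.
Suppose not. Then $\Omega_0$ is infinite. Its set of accumulation points is
nonempty, countable and compact, so it has an isolated point $u$. On one side of
$u$, the points of $\Omega_0$ near $u$ form a monotone sequence of consecutive
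points converging to $u$. They give finite rank intervals with arbitrarily many
atoms, contrary to $d<\infty$. $\qquad\Box$

\medskip

In the next three lemmas $\cl N$ is ample and $\pi$ is a representation of $\cl A$.
For a subspace $\cl S\subset\cl A$ we write $c(\cl S)=\|\pi|_{\cl S}\|_{cb}$.

\begin{lemma}\label{corner}
$c(e\cl Ae)\le\|\pi\|^5$.
\end{lemma}
\textbf{Proof} Let $X=(x_{ij})\in M_n(e\cl Ae)$ and take $s_1,\dots,s_n$ as in (a).
The operator $y=\sum_{i,j}s_ix_{ij}s_j^*$ belongs to $\cl A$, has norm at most
$\|X\|$, and satisfies $x_{ij}=s_i^*ys_j$. So $\pi(X)$ is the product of the
column $(\pi(s_i^*))$, the operator $\pi(y)$ and the row $(\pi(s_j))$. The
projections $p_i=s_is_i^*$ are mutually orthogonal and $s_i^*=s_i^*p_i$. Averaging
over signs $\epsilon_i=\pm1$, we obtain for every vector $\zeta$
$$\sum_i\|\pi(s_i^*)\zeta\|^2\le\|\pi\|^2\sum_i\|\pi(p_i)\zeta\|^2
=\|\pi\|^2\,\bb E\Big\|\pi\Big(\sum_i\epsilon_ip_i\Big)\zeta\Big\|^2
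\le\|\pi\|^4\|\zeta\|^2.$$
Thus the column has norm at most $\|\pi\|^2$. The same argument for the adjoints
bounds the row. $\qquad\Box$

\medskip

A maximal finite rank interval will be called a \textbf{run}. Since $d<\infty$,
every finite rank atom lies under a unique run. The runs are mutually orthogonal,
there are countably many of them, and their sum is $f$. Write each run as
$R=P_R-Q_R$ with $Q_R<P_R$ in $\cl N$. By maximality, $P-P_R$ has infinite rank
whenever $P\in\cl N$ and $P>P_R$. Define a complete contraction
$\Psi:\cl A\to\cl A$ and its kernel by
$$\Psi(x)=\sum_RRxR,\qquad\cl J=\{z\in\cl A:RzR=0\text{ for every run }R\}.$$

\begin{lemma}\label{move}
$c(\cl J)\le(1+\|\pi\|)^2c(e\cl Ae)$.
\end{lemma}
\textbf{Proof} We first prove the following claim. For $Z\in M_n(\cl J)$ and
$\eta>0$ there are $Z'\in M_n(\cl A)$ and a partial isometry $v=ve\in\cl A$ such
that
\begin{equation}\label{claim}
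\|Z-Z'\|\le\eta,\qquad v^*Z'\in M_n(e\cl A),\qquad Z'=eZ'+v(v^*Z').
\end{equation}

For each run $R$ we have $RZQ_R=0$ and $RZR=0$, so $RZ=RZP_R^\bot$. In particular
$RZ=0$ if $P_R=I$, and we discard such a run. Choose numbers $\eta_R>0$ with sum at
most $\eta$. For each remaining run we choose $P_R'>P_R$ in $\cl N$, and put
$F_R=P_R'-P_R$, as follows.

If $P_R$ has an immediate successor, let $P_R'$ be this successor. Otherwise $P_R$
is the strong limit of the larger members of $\cl N$. In that case, since $R$ has
finite rank, we can choose $P_R'$ with $\|RZF_R\|\le\eta_R$. Put
$$Z'=Z-\sum RZF_R,$$
the sum being taken over the runs of the second kind only. Then
$Z'\in M_n(\cl A)$ and $\|Z-Z'\|\le\eta$.

By (b) each $eF_R$ has infinite rank. So we can choose inductively partial
isometries $v_R$, with final projections $R$, whose initial projections lie under
$eF_R$ and are mutually orthogonal. We have $v_R=P_Rv_RP_R^\bot\in\cl A$. Hence
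$v=\sum_Rv_R$ is a partial isometry in $\cl A$ with $v=ve$ and $vv^*Z'=fZ'$.

For a run of the second kind, the entries of $v_R^*Z'$ have the form
$P_R'y(P_R')^\bot$. For a run of the first kind they have the form
$P_R'yP_R^\bot$, where $P_R'$ is the immediate successor of $P_R$. In both cases
they belong to $\cl A$. Summing strongly gives $v^*Z'\in M_n(e\cl A)$, and
(\ref{claim}) follows.

By (\ref{claim}), $\|\pi(Z')\|\le(1+\|\pi\|)c(e\cl A)\|Z'\|$. For fixed $n$ the
map $\pi$ is bounded on $M_n(\cl A)$, so we may let $\eta\to0$. This gives
$c(\cl J)\le(1+\|\pi\|)c(e\cl A)$.

The nest $\{N^\bot:N\in\cl N\}$ has algebra $\cl A^*$. It is ample, with the same
runs and the same projection $e$. If $Y\in M_n(e\cl A)$ then $Y\in M_n(\cl J)$, so
the claim for this nest applies to $Y^*$. After taking adjoints we obtain
$Y'\in M_n(\cl A)$ and a partial isometry $w=we\in\cl A^*$ with
$$\|Y-Y'\|\le\eta,\qquad Y'w\in M_n(\cl Ae),\qquad Y'=Y'e+(Y'w)w^*.$$
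Then $\|Y-eY'\|\le\eta$ and $eY'=eY'e+(eY'w)w^*$, where $eY'e$ and $eY'w$ lie in
$M_n(e\cl Ae)$ and $w^*\in\cl A$. As before,
$c(e\cl A)\le(1+\|\pi\|)c(e\cl Ae)$. $\qquad\Box$

\medskip

Let $\cl D\subset\cl A$ be the $\ell^\infty$-direct sum of the algebras $B(EH)$,
where $E$ ranges over the finite rank atoms.

\begin{lemma}\label{runs}
$c(\Psi(\cl A))\le d(d+1)\|\pi\|\,c(\cl D)$.
\end{lemma}
\textbf{Proof} List the atoms of each run $R$ in increasing order as
$E_{R,1},\dots,E_{R,d}$, completing the list by zeros. A matrix
$X\in M_n(\Psi(\cl A))$ is the sum of the $d(d+1)/2$ matrices
$$X^{ij}=\sum_RE_{R,i}XE_{R,j},\qquad i\le j,$$
each of norm at most $\|X\|$. Fix $i\le j$. Choose a partial isometry
$u_R\in E_{R,i}B(H)E_{R,j}$ of maximal rank, so that $u_Ru_R^*=E_{R,i}$ or
$u_R^*u_R=E_{R,j}$. Then $u=\sum_Ru_R\in\cl A$, and checking each run separately we
see that
$$X^{ij}=u\,(u^*X^{ij})+\big((I-uu^*)X^{ij}u^*\big)\,u.$$
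The two matrices in parentheses belong to $M_n(\cl D)$ and have norm at most
$\|X\|$. Hence $\|\pi(X^{ij})\|\le2\|\pi\|c(\cl D)\|X\|$. $\qquad\Box$

\begin{theorem}\label{main}
For a nest $\cl N$ on a separable Hilbert space the following are equivalent.
\begin{enumerate}
\item[(i)] The number of atoms in a finite rank interval of $\cl N$ is bounded.
\item[(ii)] Every normal representation of $\Alg(\cl N)$ is similar to a
completely contractive one.
\item[(iii)] For some $\epsilon>0$, every normal representation of $\Alg(\cl N)$
of norm at most $1+\epsilon$ is similar to a completely contractive one.
\end{enumerate}
\end{theorem}
\textbf{Proof} The implication (ii)$\Rightarrow$(iii) is trivial, and
(iii)$\Rightarrow$(i) follows from Corollary \ref{csl}.

Assume (i). A similarity between algebras is completely bounded and
$w^*$-continuous in both directions. By Lemma \ref{ample} and Theorem \ref{sim} we
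may therefore suppose that $\cl N$ is ample. Let $\pi$ be a representation of
$\cl A=\Alg(\cl N)$. Every $X\in M_n(\cl A)$ is the sum of $\Psi(X)$ and a matrix
in $M_n(\cl J)$ of norm at most $2\|X\|$. The three preceding lemmas give
\begin{equation}\label{bound}
\|\pi\|_{cb}\le d(d+1)\|\pi\|\,c(\cl D)+2(1+\|\pi\|)^2\|\pi\|^5 .
\end{equation}

Suppose now that $\pi$ is normal. Fix an orthonormal basis of each finite rank
atom. Let $\Gamma$ be the group of unitaries which act as signed permutation
matrices on finitely many of these atoms and as the identity elsewhere. It is
locally finite, hence amenable, and its span is $w^*$-dense in $\cl D+\bb CI$. By
Dixmier's theorem \cite{dix} there is an invertible $S$ with
$\|S\|\|S^{-1}\|\le\|\pi\|^2$ such that $S\pi(g)S^{-1}$ is unitary for all
$g\in\Gamma$. By normality $S\pi(\cdot)S^{-1}$ is a $*$-homomorphism on
$\cl D+\bb CI$. Thus $c(\cl D)\le\|\pi\|^2$, and $\pi$ is completely bounded by
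(\ref{bound}). $\qquad\Box$

\begin{remark}\label{nonnormal}
{\em Inequality (\ref{bound}) does not require normality. So the conditions of
Theorem \ref{main} are also equivalent to the similarity property for \emph{all}
representations, provided the $C^*$-algebra $\cl D+\bb CI$ has that property. If
the finite rank atoms have bounded ranks, this $C^*$-algebra is nuclear and
\cite{bunce}, \cite{chr} apply. In general one needs the theorem of \cite{oai},
that every bounded unital homomorphism from a unital $C^*$-algebra into $B(K)$ is
similar to a $*$-homomorphism. We use that preprint nowhere else.}
\end{remark}

\section{Contractive representations of logmodular algebras.}

Let $\cl A$ be a closed subalgebra of a unital $C^*$-algebra $\cl B$, containing
its unit. We denote by $\cl A^{-1}$ the group of invertible elements of $\cl A$,
and by $\cl P$ the set of positive invertible elements of $\cl B$. Recall that
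$\cl A$ is \textbf{logmodular} in $\cl B$ if $\{g^*g:g\in\cl A^{-1}\}$ is dense in
$\cl P$. In the two lemmas below $\cl A$ is logmodular in $\cl B$ and
$\pi:\cl A\to B(H)$ is a contractive representation.

\begin{lemma}\label{W}
There is a map $W$ from $\cl P$ to the positive operators on $H$, with $W(1)=I$,
such that for all $w,w'\in\cl P$, $\lambda>0$ and $g\in\cl A^{-1}$,
\begin{align}
&w\le\lambda w'\ \Longrightarrow\ W(w)\le\lambda W(w'),\label{mono}\\
&W(g^*wg)=\pi(g)^*W(w)\pi(g).\label{cov}
\end{align}
\end{lemma}
\textbf{Proof} If $g,h\in\cl A^{-1}$ and $g^*g\le\lambda h^*h$, then
$\|\pi(gh^{-1})\|^2\le\|gh^{-1}\|^2\le\lambda$. Hence
$\pi(g)^*\pi(g)\le\lambda\pi(h)^*\pi(h)$. So the formula
$W(g^*g)=\pi(g)^*\pi(g)$ defines a map on a dense subset of $\cl P$, and it
satisfies (\ref{mono}) and (\ref{cov}) there. In particular $\|W(w)\|\le\|w\|$.

Let $w_n$ be a sequence in this subset converging to $w\in\cl P$. For every
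$\lambda>1$ we have $w_n\le\lambda w_m$ for all large $m,n$. By (\ref{mono}) the
sequence $W(w_n)$ is Cauchy. Thus $W$ extends continuously to $\cl P$, and
(\ref{cov}) passes to the limit. So does (\ref{mono}): if $w\le\lambda w'$ and
$\lambda'>\lambda$, then approximating sequences eventually satisfy
$w_n\le\lambda'w_n'$. $\qquad\Box$

\begin{lemma}\label{F}
There is an order preserving map $F:\cl B_{sa}\to B(H)_{sa}$ such that
\begin{equation}\label{translate}
F(x+\re a)=F(x)+\re\pi(a)\qquad\text{for all }x\in\cl B_{sa},\ a\in\cl A.
\end{equation}
\end{lemma}
\textbf{Proof} For $x\in\cl B_{sa}$ and small $t>0$, (\ref{mono}) gives
$\|W(1+tx)-I\|\le t\|x\|$. Fix a free ultrafilter $\cl U$ on $\bb N$ and define
$$F(x)=w^*\text{-}\lim_{n\to\cl U}\,n\big(W(1+x/n)-I\big).$$
This map preserves order, by (\ref{mono}).

Fix $x$ and $a$, and let $t\to0$. Put $g=e^{ta/2}\in\cl A^{-1}$ and
$$w=g^*(1+tx)g,\qquad w'=1+t(x+\re a).$$
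Both elements tend to $1$, and $\|w-w'\|=O(t^2)$. So for some constant $C$ we have
$w\le(1+Ct^2)w'$ and $w'\le(1+Ct^2)w$. By (\ref{mono}),
$\|W(w)-W(w')\|=O(t^2)$. By (\ref{cov}) and the estimate $W(1+tx)=I+O(t)$,
$$W(w)=e^{t\pi(a)^*/2}\,W(1+tx)\,e^{t\pi(a)/2}=W(1+tx)+t\,\re\pi(a)+O(t^2).$$
Subtract $I$, divide by $t=1/n$ and take the limit to obtain (\ref{translate}).
$\qquad\Box$

\begin{theorem}\label{logmod}
Let $\cl A$ be logmodular in $\cl B$. Every contractive representation
$\pi:\cl A\to B(H)$ extends to a positive linear map $\Phi:\cl B\to B(H)$.
\end{theorem}
\textbf{Proof} Take $F$ as in Lemma \ref{F}. For $x,y\in\cl B_{sa}$, monotonicity
and (\ref{translate}) with $a=\pm\|x\|1$ give
$$-\|x\|I\le F(y+x)-F(y)\le\|x\|I.$$
The additive group $\cl B_{sa}$ is abelian, so it has a translation invariant mean
$\mathfrak m$ on its bounded functions. Applying $\mathfrak m$ to matrix
coefficients, define
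$$\Phi(x)=\mathfrak m_y\big(F(y+x)-F(y)\big),\qquad x\in\cl B_{sa}.$$
Then $\|\Phi(x)\|\le\|x\|$. The identity
$$F(y+x'+x)-F(y)=\big(F((y+x')+x)-F(y+x')\big)+\big(F(y+x')-F(y)\big)$$
and the invariance of $\mathfrak m$ show that $\Phi$ is additive. Being bounded,
it is real linear. It is positive because $F$ preserves order. By
(\ref{translate}), $\Phi(\re a)=\re\pi(a)$ for every $a\in\cl A$. Applying this to
$a$ and to $-ia$, we see that the complex linear extension of $\Phi$ agrees with
$\pi$ on $\cl A$. $\qquad\Box$

\begin{corollary}\label{uniform}
Let $\cl A$ be a logmodular subalgebra of $C(X)$, where $X$ is a compact Hausdorff
space. Every contractive representation of $\cl A$ is completely contractive, and
is the compression of the restriction to $\cl A$ of a $*$-representation of
$C(X)$. In particular this holds for $H^\infty\subset L^\infty(\bb T)$.
\end{corollary}
\textbf{Proof} A positive map on $C(X)$ is completely positive, so Stinespring's
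theorem applies to $\Phi$ \cite[Theorems 3.11 and 4.1]{paul}. The algebra
$H^\infty$ is logmodular because each positive invertible function in
$L^\infty(\bb T)$ is the squared modulus of an invertible outer function.
$\qquad\Box$

\section{Applications and examples.}

Theorem \ref{main} shows that the normal similarity property depends on the ranks
of the atoms, which $\Delta$-equivalence does not preserve. We can say exactly when
this matters. For a nest $\cl N$ let $s(\cl N)$ be the supremum of the integers $m$
such that some interval is a sum of $m$ atoms, of arbitrary ranks.

\begin{proposition}\label{morita}
Let $\cl A=\Alg(\cl N)$ be a separably acting nest algebra.
\begin{enumerate}
\item[(i)] $\cl A$ is $\Delta$-equivalent to a separably acting nest algebra with
the normal similarity property.
\item[(ii)] Every separably acting nest algebra which is $\Delta$-equivalent to
$\cl A$ has the normal similarity property if and only if $s(\cl N)<\infty$.
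\end{enumerate}
\end{proposition}
\textbf{Proof} (i) The nest $\{N\otimes I:N\in\cl N\}$ on $H\otimes\ell^2$ has
depth $0$. Its algebra is $\Delta$-equivalent to $\cl A$ by Theorem \ref{delta},
and Theorem \ref{main} applies.

(ii) The number $s(\cl N)$ depends only on the order type of $\cl N$, and
$d(\cl N)\le s(\cl N)$. So if $s(\cl N)<\infty$, Theorems \ref{delta} and
\ref{main} give the property throughout the class. For the converse, let
$p\in\cl N'$ be the sum of the projection onto the complement of the atoms and of
one rank one subprojection of each atom. No nonzero projection of $\cl N''$ is
orthogonal to $p$, so restriction to $pH$ is a $*$-isomorphism on $\cl N''$. By
Theorem \ref{delta} the algebra of the restricted nest is $\Delta$-equivalent to
$\cl A$. All atoms of that nest have rank one, so its depth is $s(\cl N)$. Now use
Theorem \ref{main}. $\qquad\Box$

\begin{example}
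{\em The algebras of upper triangular operators on $\ell^2(\bb N)$ and on
$\ell^2(\bb Z)$ fail the normal similarity property. So does every block upper
triangular algebra with infinitely many consecutive finite blocks, however fast
their sizes grow. The upper triangular operators on $\ell^2(\bb Q)$ have the
similarity property, although all atoms have rank one, because the depth is $1$.
The same holds for a nest whose atoms are ordered like $\bb N$ and have ranks
$1,\infty,1,\infty,\dots$. By Theorem \ref{delta} the algebra of this last nest is
$\Delta$-equivalent to the upper triangular algebra on $\ell^2(\bb N)$.}
\end{example}

\begin{example}
{\em Let $\varphi$ be a continuous self-map of a nonempty compact Hausdorff space
$X$. The semicrossed product $C(X)\times_\varphi\bb Z_+$ is generated by $C(X)$ and
an isometry $u$ with $hu=u(h\circ\varphi)$. For $x\in X$ it has a completely
contractive representation on $\ell^2(\bb Z_+)$ in which $u$ is the unilateral
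shift and $h$ is the diagonal operator with entries $h(\varphi^j(x))$. Compressing
to the first $n+1$ basis vectors, taken in reverse order, gives an $n$-chain with
$a=u$. By Theorem \ref{chain}, no such semicrossed product has the similarity
property. When $X$ is a point the algebra is the disc algebra, and we recover
Pisier's theorem \cite{pis1} that a polynomially bounded operator need not be
similar to a contraction.}
\end{example}

\begin{remark}
{\em (i) Suppose that a separably acting nest has no finite rank atoms. Lemmas
\ref{ample} and \ref{corner}, with $\epsilon\to0$ in Theorem \ref{sim}, give
$\|\pi\|_{cb}\le\|\pi\|^5$ for every representation of its algebra. So all its
contractive representations, normal or not, are completely contractive.

(ii) The algebra of a countable nest is logmodular in $B(H)$ \cite{lar}, so
Theorem \ref{logmod} applies to it. For noncommutative $\cl B$, however, that
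theorem gives positivity only. We have not decided whether a contractive,
non-normal representation of the upper triangular operators on $\ell^2(\bb N)$ must
be completely contractive. For CSL algebras which are not nest algebras we have
only the necessary condition of Corollary \ref{csl}.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{bunce} J.W. Bunce, The similarity problem for representations of
$C^*$-algebras, \emph{Proc. Amer. Math. Soc.} 81 (1981), 409--414.

\bibitem{chr} E. Christensen, On non self-adjoint representations of
$C^*$-algebras, \emph{Amer. J. Math.} 103 (1981), 817--833.

\bibitem{cm} B. Collins and C. Male, The strong asymptotic freeness of Haar and
deterministic matrices, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014), 147--163.

\bibitem{dav} K.R. Davidson, \emph{Nest Algebras}, Longman, 1988.

\bibitem{dp} K.R. Davidson and V.I. Paulsen, Polynomially bounded operators,
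\emph{J. Reine Angew. Math.} 487 (1997), 153--170.

\bibitem{dix} J. Dixmier, Les moyennes invariantes dans les semi-groupes et leurs
applications, \emph{Acta Sci. Math. (Szeged)} 12 (1950), 213--227.

\bibitem{ele} G.K. Eleftherakis, Morita type equivalences and reflexive algebras,
arXiv:0709.0600.

\bibitem{fs} C. Foia\c{s} and I. Suciu, On operator representation of logmodular
algebras, \emph{Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys.} 16
(1968), 505--509.

\bibitem{haa} U. Haagerup, Solution of the similarity problem for cyclic
representations of $C^*$-algebras, \emph{Ann. of Math.} 118 (1983), 215--240.

\bibitem{hp} U. Haagerup and G. Pisier, Bounded linear operators between
$C^*$-algebras, \emph{Duke Math. J.} 71 (1993), 889--925.

\bibitem{ht} U. Haagerup and S. Thorbj{\o}rnsen, A new application of random
matrices: $\mathrm{Ext}(C^*_{red}(F_2))$ is not a group, \emph{Ann. of Math.} 162
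(2005), 711--775.

\bibitem{jp} M. Junge and G. Pisier, Bilinear forms on exact operator spaces and
$B(H)\otimes B(H)$, \emph{Geom. Funct. Anal.} 5 (1995), 329--363.

\bibitem{lar} D.R. Larson, Nest algebras and similarity transformations,
\emph{Ann. of Math.} 121 (1985), 409--427.

\bibitem{lm} C. Le Merdy, The weak$^*$ similarity property on dual operator
algebras, \emph{Integral Equations Operator Theory} 37 (2000), 72--94.

\bibitem{lin} J. Lindenstrauss, On nonlinear projections in Banach spaces,
\emph{Michigan Math. J.} 11 (1964), 263--287.

\bibitem{oai} OpenAI, Kadison's similarity theorem through uniform derivation
estimates, preprint, September 2026, github.com/openai/math.

\bibitem{paul} V.I. Paulsen, \emph{Completely Bounded Maps and Operator Algebras},
Cambridge University Press, 2002.

\bibitem{ppw} V.I. Paulsen, S.C. Power and J.D. Ward, Semi-discreteness and
dilation theory for nest algebras, \emph{J. Funct. Anal.} 80 (1988), 76--87.

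\bibitem{pr} V.I. Paulsen and M. Raghupathi, Representations of logmodular
algebras, \emph{Trans. Amer. Math. Soc.} 363 (2011), 2627--2640.

\bibitem{pis1} G. Pisier, A polynomially bounded operator on Hilbert space which is
not similar to a contraction, \emph{J. Amer. Math. Soc.} 10 (1997), 351--369.

\bibitem{pis2} G. Pisier, The similarity degree of an operator algebra,
\emph{St. Petersburg Math. J.} 10 (1999), 103--146.

\bibitem{pis3} G. Pisier, Similarity problems and length, \emph{Taiwanese J.
Math.} 5 (2001), 1--17.

\end{thebibliography}

\end{document}
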